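\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{definition}{Definition}[subsection]
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}{Proposition}[subsection]
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}{Corollary}[subsection]
\newtheorem{rem}{Remark}[subsection]
\newenvironment{remark}{\begin{rem}\rm}{\end{rem}}
\newenvironment{proof}{\noindent\textbf{Proof.}\ }{\hspace*{\fill}$\Box$\medskip}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cay}{\mathrm{Cay}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\lc}[2]{{}^{#1}{#2}}

\begin{document}

\title{Rips Complexes for Groups of Type $F_*$ and $F_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a contractible Vietoris--Rips complex for every group of type $F_*$, and an $(n-1)$-connected one for every group of type $F_n$, with no restriction on torsion.
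\end{abstract}

\section{Introduction}

Contractible Vietoris--Rips complexes of groups have so far been found one geometry at a time. Rips proved that those of a hyperbolic group are contractible at all large scales \cite[III.$\Gamma$.3.23]{BH}. Zaremsky \cite{Z1} asked whether the same holds for $\Z^n$ with its standard word metric. Virk \cite{Virk} showed that it does, and a shorter proof is given in \cite{Z2}. Products of two free groups are treated in \cite{LS}, and affine Coxeter groups are studied in \cite{DZ}; see also \cite{HZ}. A group with a contractible Rips complex acts properly and cocompactly on a contractible complex, that is, it is of type $F_*$. Decker and Zaremsky \cite{DZ} ask whether, conversely, every group of type $F_*$ has a contractible Rips complex for some finite generating set and some finite scale. They also ask whether every group of type $F_n$ has an $(n-1)$-connected one. They note that this holds for $n\leq 2$ and record it as open for $n\geq 3$.

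We answer both questions in the affirmative. Apart from the case of virtually nilpotent groups, the answers come from a realization theorem. If $G$ is not virtually nilpotent, then a connected complex with a proper cocompact $G$-action is equivariantly homotopy equivalent to a Rips complex of $G$, provided that no nontrivial element with finitely many conjugates has a fixed point. The closest earlier construction we know is due to Adamaszek \cite{Ad}, who clusters copies of a given complex inside the clique complex of a Cayley graph of a suitably chosen finite group. Here the group is prescribed, and the loops created by the gluing have to be removed again.

Section 2 sets up the language of graphs with finitely many vertex orbits and of \emph{foldings}, which identify vertices without creating triangles. An unwanted triangle is an equation of degree at most three over $G$, and section 3 shows that finitely many such equations can be avoided simultaneously. The hard case is $tatbtc=1$, which includes $t^3=1$. It leads to a result of independent interest: a finitely generated group covered by the solution sets of finitely many such equations is virtually nilpotent.

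In section 4 we fold a given complex onto a Cayley graph and then fill the resulting loops with discs. Each interior vertex of a disc must itself be folded onto the group, which creates another loop. We escape this circle with a random pool of new generators, whose pairwise products supply the vertices for all the discs that the pool itself requires. No element of infinite order is needed. Section 5 treats virtually nilpotent groups by a geometric argument and deduces the two answers.

The generating sets we obtain are large and depend on the complex to be realized. We make no claim about a generating set given in advance, or about all sufficiently large scales.

\section{Rips Complexes and Foldings}

Throughout, $G$ is a finitely generated group. Generating sets are finite and symmetric and do not contain $1$. We write $g^h=h^{-1}gh$ and $\lc{h}{g}=hgh^{-1}$. An element is \emph{almost central} if it has finitely many conjugates. These elements form a normal subgroup, and the centralizer of any other element has infinite index.

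\subsection{Rips Complexes}

\begin{definition}
The clique complex $\Cl(Y)$ of a graph $Y$ has the finite complete subgraphs as simplices. For a generating set $S$, let $\Cay(G,S)$ be the graph on $G$ with edges $\{g,gs\}$, $s\in S$, and put $R(S)=\Cl(\Cay(G,S))$.
\end{definition}

\begin{remark}
$R(S)$ is the Vietoris--Rips complex at scale $1$ of the word metric of $S$. The complex at a larger scale is $R(S')$, where $S'$ is a ball with $1$ removed. So the connected Rips complexes of $G$ are exactly the $R(S)$.
\end{remark}

\begin{definition}
A $G$-complex is a connected simplicial complex with a simplicial $G$-action having finite stabilizers and finitely many orbits of simplices. $G$ is of type $F_*$ if there is a contractible $G$-complex, and of type $F_n$, $n\geq1$, if there is an $(n-1)$-connected $G$-complex with free action.
\end{definition}

By equivariant simplicial approximation, $G$-CW complexes give the same classes of groups. Each $R(S)$ is a $G$-complex. We write $\simeq_G$ for equivariant homotopy equivalence. Given closed edge paths $\gamma_1,\dots,\gamma_k$ in $X$, we let $X[\gamma_1,\dots,\gamma_k]$ be the result of attaching a free orbit $G\times D^2$ of $2$-cells along the translates of each of them.

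\begin{lemma}\label{fibre}
Let $f:X'\to X$ be a simplicial map.
\begin{enumerate}
\item[(i)] If the preimage of every closed simplex is contractible, then $f$ is a homotopy equivalence.
\item[(ii)] If $f$ is equivariant and each such preimage is a simplex, then $f$ is an equivariant homotopy equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is Quillen's Theorem A \cite{Q} for the face posets. For (ii), send each vertex to the barycentre of its fibre and extend affinely. This gives an equivariant section $s$, and $sf$ is linearly homotopic to the identity.
\end{proof}

\subsection{$G$-Graphs}

\begin{definition}
A $G$-graph is a locally finite simple graph on a vertex set $G\times V$, with $V$ finite, which is invariant under left multiplication. An oriented edge from $(g,i)$ to $(gc,j)$ has type $(i,c,j)$. If $i=j$, then $c$ is called a loop label. The graph is tame if no loop label is almost central.
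\end{definition}

There are finitely many types. A connected $G$-graph with $|V|=1$ is a Cayley graph.

\begin{proposition}\label{blowup}
Let $X$ be a $G$-complex in which no nontrivial almost central element has a fixed point. There is a connected tame $G$-graph $Y$ with $\Cl(Y)\simeq_G X$.
\end{proposition}

\begin{proof}
After a barycentric subdivision, $X$ is a clique complex and vertices in the same orbit are never adjacent. Let $(x_i)_{i\in V}$ represent the vertex orbits. Join distinct pairs $(g,i)$ and $(h,j)$ if $gx_i$ and $hx_j$ are equal or adjacent. The loop labels are the nontrivial elements of the stabilizers of the $x_i$, and lemma \ref{fibre}(ii) applies to $(g,i)\mapsto gx_i$.
\end{proof}

\subsection{Foldings}

\begin{definition}
A folding is an equivariant map of $G$-graphs which is surjective on vertices, maps edges bijectively to edges, and is surjective on triangles.
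\end{definition}

Foldings are closed under composition.

\begin{proposition}\label{repair}
If a connected $G$-graph $Y$ folds onto $\Cay(G,S)$, then there are embedded cycles $\gamma_1,\dots,\gamma_k$ in $\Cay(G,S)$ with $\Cl(Y)\simeq_G R(S)[\gamma_1,\dots,\gamma_k]$.
\end{proposition}

\begin{proof}
Each edge of a clique in $\Cay(G,S)$ lifts uniquely. Two of its edges with a common vertex lie in a triangle, so their lifts agree at that vertex. Hence the folding is bijective on simplices of positive dimension, and $R(S)$ arises from $\Cl(Y)$ by identifying vertices only.

We make the identifications one orbit at a time. Let $X'$ be an intermediate quotient. Among the pairs of distinct vertices of $X'$ with the same image in $R(S)$, choose a pair $a,b$ at minimal distance, and a shortest edge path $\gamma$ between them. By minimality the image of $\gamma$ is an embedded cycle. Its length is at least three because $X'$ and $R(S)$ have the same edges. The vertices $a,b$ lie in different free orbits.

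For each $g\in G$, attach an arc from $ga$ to $gb$ and a $2$-cell bounded by this arc and $g\gamma$. Then contract each of the arcs, which are pairwise disjoint. Neither operation changes the equivariant homotopy type. The result is $X''[\gamma]$, where $X''$ has one vertex orbit fewer than $X'$. Repeat, carrying along the cells already attached.
\end{proof}

\section{Equations of Degree at Most Three}

\subsection{Large Sets}

\begin{definition}
A finite subset of $G$ is wide if it lies in no coset of a subgroup of infinite index. A set $E\subseteq G$ is large, with witness a finite set $F$, if for every finite $K\subseteq G$ there is a $g\in G$ such that $gkF$ meets $E$ for all $k\in K$.
\end{definition}

Left and right cosets give the same notion of wideness. Right translates of large sets are large, and so are their images in quotient groups. Large sets are usually called piecewise syndetic, and lemma \ref{partition} below is standard (cf.\ \cite{HS}).

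\begin{lemma}\label{neumann}
For every $C$ there is a finite $U\subseteq G$ such that, whenever $U$ is the union of $C$ subsets, one of them is wide.
\end{lemma}

\begin{proof}
Otherwise every ball has a $C$-colouring without a wide colour class. A pointwise limit of such colourings is a colouring of $G$ with no wide monochromatic set. For a nonempty colour class $Z$, the subgroup $\langle Z^{-1}Z\rangle$ then has infinite index, because subgroups of finite index are finitely generated. So $G$ is a finite union of cosets of subgroups of infinite index. This is impossible by B.~H.~Neumann's lemma \cite{N}.
\end{proof}

\begin{lemma}\label{partition}
If a finite union of sets is large, then one of the sets is large.
\end{lemma}

\begin{proof}
Let $E\cup E'$ be large with witness $F$, and suppose that $E$ is not large. There is a finite $K_1$ such that, for every $h$, some $hk_1F$ with $k_1\in K_1$ misses $E$. Applying the largeness of $E\cup E'$ to the sets $KK_1$ shows that $E'$ is large with witness $K_1F$.
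\end{proof}

\begin{lemma}\label{box}
Every large set $Z$ contains a product $EB$, where $E$ is large and $B$ is a finite set which contains $1$ and generates a subgroup of finite index.
\end{lemma}

\begin{proof}
Let $F$ be a witness for $Z$, and take $U$ from lemma \ref{neumann} with $C=|F|$. The set $T$ of those $g$ for which $guF$ meets $Z$ for all $u\in U$ is large, with witness $\{1\}$. For each $g\in T$ there are $f\in F$ and a wide $U'\subseteq U$ with $gU'f\subseteq Z$. By lemma \ref{partition}, one pair $(U',f)$ serves for a large set $T'$ of elements $g$. Pick $b\in U'f$ and put $E=T'b$ and $B=b^{-1}U'f$.
\end{proof}

\subsection{Short Equations}

\begin{definition}
A short equation is an equation $c_1t^{\eta_1}\cdots c_kt^{\eta_k}=1$ in the unknown $t$, with $k\leq3$, $c_i\in G$, $\eta_i=\pm1$ and $\sum\eta_i\neq0$.
\end{definition}

Up to inversion and cyclic permutation, it has one of the forms
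\[ ta=1,\qquad tatb=1,\qquad c^tatb=1,\qquad tatbtc=1. \]
We compare the equation at several translates of one solution. This is a familiar device in the study of laws that hold on large sets or with positive probability (cf.\ \cite{JW,ABGK}).

\begin{lemma}\label{square}
If $s$, $ps$, $qs$ and $pqs$ solve $tatbtc=1$, and $\sigma=sc$, then
\[ (p^q)^\sigma=q\,p^\sigma\,(\lc{p}{q})^{-1}. \]
\end{lemma}

\begin{proof}
Since $sb=(sa)^{-1}\sigma^{-1}$, an element $us$ is a solution exactly when $u\cdot\lc{sa}{u}\cdot u^\sigma=1$, that is, when $u^\sigma u=(\lc{sa}{u})^{-1}$. The right-hand side is an antihomomorphism in $u$. Hence $p^\sigma q^\sigma pq=q^\sigma q\,p^\sigma p$, which rearranges to the assertion.
\end{proof}

\begin{proposition}\label{cubic}
Suppose that $G$ is infinite and has no nontrivial almost central element. Then every large set $Z$ has a finite subset on which no short equation holds identically.
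\end{proposition}

\begin{proof}
Three applications of lemma \ref{box} give $Z\supseteq EB_1B_2B_3$, where $E$ is large and each $B_i$ is finite, contains $1$ and generates a subgroup of finite index. In particular $B_i\neq\{1\}$, and the centralizer of $B_i$ is trivial.

Let $F$ be a witness for $E$ and fix $v_0\in B_2\setminus\{1\}$. By lemma \ref{neumann} there is a finite set $K_0$ which is not covered by $|F|^2$ cosets of subgroups of infinite index. Put
\[ K=K_0\cup\{\lc{kf}{(v_0^{-1})}\mid k\in K_0,\ f\in F\}. \]
Choose $g$ such that $gkF$ meets $E$ for all $k\in K$, and let $E_0=E\cap gKF$. We claim that $E_0B_1B_2B_3$ is the required set. Suppose that a short equation holds on it.

The first form has only one solution. For the second and third, fix $e\in E_0$ and $w\in B_3\setminus\{1\}$. If both $t$ and $tw$ are solutions, substitution gives
\[ w^{at}=w^{-1}\qquad\mbox{or}\qquad w^{at}=bwb^{-1}w^{-1} \]
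respectively. This holds for all $t\in eB_2$, so $aeB_2$ lies in a coset of the centralizer of $w$. That is impossible, since $B_2$ is wide.

There remains $tatbtc=1$. For $e\in G$ define the tuple
\[ x(e)=\left((\lc{ce}{q})^{-1}\;\lc{wce}{q}\right)_{q\in B_1,\ w\in B_3}. \]
The map $x$ is injective. Indeed, if $x(e)=x(e')$, then $\lc{ce'}{q}\,(\lc{ce}{q})^{-1}$ commutes with every $w\in B_3$ and is therefore trivial. So $e^{-1}e'$ commutes with every $q\in B_1$, and $e=e'$.

Now let $e,e'\in E_0$, $q\in B_1$, $v\in B_2$ and $w\in B_3$. Apply lemma \ref{square} with $s=evw$ and $p=e'e^{-1}$, and with $\bar q=\lc{e}{q}$ in place of $q$. Conjugating the result by $wc$ gives
\[ (p^{\bar q})^{ev}=\lc{wce}{q}\cdot\rho\cdot(\lc{wce'}{q})^{-1},\qquad \rho=(ev)^{-1}(e'v). \]
The left-hand side does not depend on $w$. Comparison with $w=1$ yields $x(e)\rho=\rho\,x(e')$, entry by entry. Thus the tuple
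\[ y(v)=\lc{ev}{x(e)} \]
is the same for all $e\in E_0$. Let $H$ be the common centralizer of the entries of $y(1)$. We have $x(e)=y(1)^e$ and $y(v_0)=y(1)^{ev_0^{-1}e^{-1}}$. Consequently
\begin{enumerate}
\item[(a)] the cosets $He$, $e\in E_0$, are pairwise distinct;
\item[(b)] the coset $Hev_0^{-1}e^{-1}$ is the same for all $e\in E_0$.
\end{enumerate}

For $k\in K_0$ choose $f_k\in F$ with $gkf_k\in E_0$, and put $\kappa_k=\lc{kf_k}{(v_0^{-1})}\in K$. By (b), the coset $Hg\kappa_k$ does not depend on $k$. The pair $(f_k,\kappa_k)$ confines $k$ to a coset of the centralizer of $\lc{f_k}{v_0}$, so by the choice of $K_0$ the $\kappa_k$ take more than $|F|$ values. Hence there are two different values $\kappa,\kappa'$ and one $f\in F$ such that $g\kappa f$ and $g\kappa'f$ both belong to $E_0$. But $Hg\kappa f=Hg\kappa'f$, contradicting (a).
\end{proof}

\subsection{Exceptional Sets}

\begin{definition}
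A subset of $G$ is exceptional if it is the solution set of a short equation or a coset of a subgroup of infinite index.
\end{definition}

Translates of exceptional sets are exceptional. We use the following theorem of Duguid and McLain \cite{DM}, in the form stated in \cite{FV}: a finitely generated group which is not virtually nilpotent has an infinite quotient with no nontrivial almost central element. The almost central elements of such a group lie in the kernel, so they form a subgroup of infinite index.

\begin{theorem}\label{avoid}
Suppose that $G$ is not virtually nilpotent. For every $C$ there is a finite set $U\subseteq G$ which is not covered by any $C$ exceptional sets.
\end{theorem}

\begin{proof}
Otherwise a limit of colourings of balls gives a $C$-colouring of $G$ in which every finite monochromatic set lies in an exceptional set. Some colour class $Z$ is large by lemma \ref{partition}. It contains a wide set by lemma \ref{box}. Proposition \ref{cubic}, applied to the image of $Z$ in the quotient above, shows that $Z$ also contains a finite set on which no short equation holds identically. The union of these two sets lies in no exceptional set, a contradiction.
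\end{proof}

\begin{remark}
The hypothesis cannot be dropped. In the plane group $\Z^2\rtimes\langle r\rangle$, with $r$ a rotation of order three, every element satisfies $t^3=1$ or $(tr)^3=1$.
\end{remark}

\begin{corollary}\label{theta}
Suppose that $G$ is not virtually nilpotent, and let $B(\ell)$ denote the ball of radius $\ell$ for some generating set. For every $C$ there is a $\theta>0$ such that, for all large $\ell$, any $C$ exceptional sets miss at least $\theta|B(\ell)|$ elements of $B(\ell)$.
\end{corollary}

\begin{proof}
Take $U$ from the theorem, say $U\subseteq B(\ell_0)$. For each $g\in B(\ell-\ell_0)$ some element of $gU$ is missed, and no element arises from more than $|U|$ values of $g$. Since $|B(\ell)|\leq|B(\ell-\ell_0)|\,|B(\ell_0)|$, we may take $\theta=1/(|U|\,|B(\ell_0)|)$.
\end{proof}

\section{Rips Complexes of Prescribed Homotopy Type}

In this section $G$ is not virtually nilpotent. A generating set is called \emph{tame} if it contains no almost central element.

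\subsection{Merging Orbits}

Let $Y$ be a $G$-graph on $G\times V$ and let $0,j\in V$ be distinct. To \emph{merge $j$ into $0$ with offset $t$} is to identify $(g,j)$ with $(gt,0)$ for all $g$.

\begin{lemma}\label{merge}
Let $Y$ be tame, with at most $n$ types. For $t$ outside at most $4n^3$ exceptional sets, merging $j$ into $0$ with offset $t$ is a folding onto a tame $G$-graph.
\end{lemma}

\begin{proof}
Consider $k\leq3$ oriented edges of $Y$ whose images form a closed path. Say that there is a \emph{jump} wherever the end of one edge differs from the start of the next, cyclically. A jump from orbit $j$ to orbit $0$ multiplies the group coordinate by $t$, and a jump in the other direction multiplies it by $t^{-1}$. Going once around gives an equation in $t$, determined by the $k$ types.

Suppose that there is a jump. If the exponent sum is nonzero, the equation is short. Otherwise there are exactly two jumps, in opposite directions. As $k\leq 3$, one of the two stretches between them is a single edge, which begins and ends in the same orbit. The equation then says that $t^{\pm1}$ conjugates a loop label to a given element. Its solutions lie in a coset of a centralizer of infinite index.

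So, outside at most $n+n^2+n^3$ exceptional sets, there are no jumps. For $k=1,2,3$ this says respectively that no edge is collapsed, that no two edges are identified, and that every triangle lifts. The new loop labels are conjugates of old ones or have the form $(ct)^{\pm1}$ with $(0,c,j)$ a type. None is almost central if $t$ avoids $n$ further cosets of the subgroup of almost central elements.
\end{proof}

\subsection{Discs with Collars}\label{discs}

Let $S$ be a tame generating set and $(p_r)_{r\in\Z/L}$ an embedded cycle in $\Cay(G,S)$, so $L\geq3$. Put $x_r=p_{r-1}^{-1}p_r\in S$. Triangulate the polygon with vertex set $\Z/L$ by a zigzag of diagonals, so that each vertex lies in at most three triangles. Every clique of this triangulation lies in one of its triangles.

Given elements $u_r,v_r\in G$, we introduce \emph{disc letters} with values
\[ t_r=u_rv_r,\qquad y_r=x_rt_r,\qquad z_{rr'}=t_r^{-1}p_r^{-1}p_{r'}t_{r'}, \]
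where $rr'$ runs over the sides and diagonals of the triangulation. Every letter has a formal inverse, and that of $z_{rr'}$ is $z_{r'r}$. The letters satisfy
\[
\begin{array}{llll}
\mbox{(A)} & u_rv_r=t_r, & \qquad\mbox{(B)} & x_rt_r=y_r,\\
\mbox{(C)} & t_{r-1}z_{r-1,r}=y_r, & \qquad\mbox{(D)} & z_{rr'}z_{r'r''}=z_{rr''},
\end{array}
\]
with one relation (D) for each triangle. The relations (B) and (C) describe a collar between the cycle $(p_r)$ and the closed path $(p_rt_r)$, and the relations (D) fill the latter.

For a triangle $W$ of the triangulation, let $Y_W$ be the following $G$-graph. Its orbit $0$ carries $\Cay(G,S)$. For each $r\in W$ there are two more orbits $d_r,e_r$. The additional types are
\[ (0,1,d_r),\quad(d_r,1,e_r),\quad(0,1,e_r),\quad(0,x_r,e_r),\quad(e_r,p_r^{-1}p_{r'},e_{r'}) \]
for distinct $r,r'\in W$, together with their reverses. This graph is tame and has $|S|+30$ types. If $d_r$ and $e_r$ are merged into $0$ with offsets $u_r$ and $t_r$, these edges acquire the labels $u_r$, $v_r$, $t_r$, $y_r$ and $z_{rr'}$.

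\begin{definition}
The family $(u_r,v_r)$ is sound if, for every triangle $W$, this merging of $Y_W$ is a folding onto a tame Cayley graph.
\end{definition}

\begin{lemma}\label{choice}
Choose $u_0,v_0,u_1,v_1,\dots$ in this order. The family is sound provided that each element avoids at most $12(|S|+30)^3$ exceptional sets, which are determined by $S$, the cycle and the earlier choices.
\end{lemma}

\begin{proof}
Merge the orbits in the order $d_0,e_0,d_1,e_1,\dots$. Each occurs in at most three graphs $Y_W$, and we apply lemma \ref{merge} to each of these, with the earlier orbits already merged. Foldings preserve the number of types. The conditions on $t_r=u_rv_r$ translate into conditions on $v_r$.
\end{proof}

\begin{lemma}\label{local}
Let the family be sound and let $W$ be a triangle. None of the letters $u_r,v_r,t_r,y_r,z_{rr'}$ with $r,r'\in W$ has an almost central value. If a nonempty word of length at most three in these letters, their inverses and the elements of $S$ is trivial in $G$, then it is a word in $S$, or a letter followed by its inverse, or one of the relations (A)--(D) up to inversion and cyclic permutation.
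\end{lemma}

\begin{proof}
By the definition of soundness, it suffices to list the triangles of $Y_W$ not contained in orbit $0$. The vertex $(g,d_r)$ has only the neighbours $(g,0)$ and $(g,e_r)$, which gives (A). The neighbours of $(p_r,e_r)$ in orbit $0$ are $p_{r-1}$ and $p_r$, which gives (B). Its only neighbour in orbit $e_{r'}$ is $(p_{r'},e_{r'})$. Since the cycle is embedded, these two have a common neighbour in orbit $0$ only if $r'=r\pm1$, and then exactly one. This gives (C). The remaining triangles give (D).
\end{proof}

\subsection{Attaching a 2-Cell}

A disc uses new generators $u_r,v_r$, and each of them needs a disc of its own to express it in the old generators. We therefore let many discs share these generators. The sharing follows a hypergraph without short cycles, built by the usual greedy procedure.

\begin{lemma}\label{blocks}
Let $k\geq2$ and $M=10k^5$. There are sets $D_m\subseteq\{1,\dots,M\}\setminus\{m\}$ of size $k-1$, for $0\leq m\leq M$, such that the blocks $\hat D_m=D_m\cup\{m\}$ have the following properties: two blocks share at most one point, and no three blocks meet pairwise in three distinct points.
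\end{lemma}

\begin{proof}
Build the blocks in order, starting $\hat D_m$ with $m$. Each further point is chosen among those which lie in fewer than $2k$ earlier blocks and which are not joined to a point already in $\hat D_m$ by a chain of at most two earlier blocks. The first condition excludes at most $M/2$ points. Every point lies in at most $2k+1$ blocks, so the second excludes at most $k(2k^2)^2<M/2$ points, counting those already chosen.
\end{proof}

\begin{proposition}\label{cell}
Let $S$ be a tame generating set and $\gamma$ an embedded cycle in $\Cay(G,S)$. There is a tame generating set $S'\supseteq S$ with $R(S')\simeq_G R(S)[\gamma]$ relative to $R(S)$.
\end{proposition}

\begin{proof}
\emph{Step 1: the pool and its discs.} Take $\theta$ from corollary \ref{theta}, for the balls $B(\ell)$ of $S$ and $C=12(|S|+32)^3$. Let $\ell$ be large, and at least the length of $\gamma$. Apply lemma \ref{blocks} with $k=2\ell(\ell+1)+1$, and divide each $D_m$ into $2(\ell+1)$ lists of $\ell$ indices. Note that $k$ and $M$ are polynomials in $\ell$. Let $\xi_1,\dots,\xi_M$ be independent uniform random elements of $B(\ell)$.

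Call $\xi_m$ \emph{admissible} if it is not almost central and if $\xi_m\xi_m^{-1}$ and $\xi_m^{-1}\xi_m$ are the only words of length at most three in $S$ and the letters $\xi_m^{\pm1}$ which involve $\xi_m$ and are trivial in $G$. Let $I$ be the set of the corresponding indices $m$.

Fix in advance a geodesic from $1$ to each element of $B(\ell)$. For $m\in I$, the geodesic to $\xi_m$ and the edge $\xi_m$ form an embedded cycle $\gamma_m$, of length at most $\ell+1$, for the tame generating set $S\cup\{\xi_m^{\pm1}\}$. For $m=0$ we use the cycle $\gamma_0=\gamma$ and the generating set $S$.

For every $m\in I\cup\{0\}$ we try to build a disc on $\gamma_m$ as in section \ref{discs}. We assign one list of $D_m$ to each of $u_0,v_0,u_1,\dots$, and take from it the first $\xi_i$ which avoids the sets of lemma \ref{choice}. These sets depend only on $\xi_m$ and the earlier lists. So the probability that some list of some disc is exhausted is at most
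\begin{equation}\label{p1}
2(M+1)(\ell+1)(1-\theta)^\ell .
\end{equation}

\emph{Step 2: loose words.} For $0\leq r\leq\ell$, let $p^m_r$ be the $r$th vertex of the geodesic to $\xi_m$, or of $\gamma$ if $m=0$. Put $p^m_r=1$ if there is no such vertex. Whatever choices are made in step 1, each disc letter of disc $m$ is given by one of the expressions
\[ c\,\xi_i\xi_j\qquad\mbox{or}\qquad(\xi_i\xi_j)^{-1}c\,\xi_{i'}\xi_{j'},\qquad c=(p^m_r)^{-1}p^m_{r'}, \]
with distinct $i,j,i',j'\in D_m$. We call the two or four indices from $D_m$ the \emph{pivots} of the expression. Its \emph{support} consists of its pivots and $m$. The expression $\xi_i$ has pivot $i$ and support $\{i\}$, and elements of $S$ have empty support. An inverse has the same pivots and support.

A word of length at most three in all these expressions is \emph{loose} if one of its letters has a pivot outside the supports of the other letters. Conditioning on all variables except that pivot shows that a loose word is trivial with probability at most $1/|B(\ell)|$. The number of words is bounded by a polynomial $P(\ell)$. So the probability that some loose word is trivial is at most
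\begin{equation}\label{p2}
P(\ell)/|B(\ell)|.
\end{equation}

A group of polynomial growth is virtually nilpotent \cite{G}. Hence (\ref{p2}) is less than $1/2$ for infinitely many $\ell$, while (\ref{p1}) tends to $0$. We fix $\ell$ and an outcome in which all the discs are sound and no loose word is trivial. By lemma \ref{local}, each $u_r$ and $v_r$ of each disc is admissible, so its index belongs to $I$. Let $S'$ consist of $S$, the $\xi_m$ with $m\in I$, the values of all disc letters, and their inverses. It is tame.

\emph{Step 3: the short relations of $S'$.} Consider a nonempty word of length at most three in these letters which is trivial in $G$. We show that it is a word in $S$, a letter followed by its inverse, or a relation (A)--(D) of one of the discs. The word is not loose. If it contains no disc letter, then it involves at most one $\xi_m$, and the claim follows from admissibility.

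Suppose that it contains letters of two different discs. Then some disc $m$ contributes exactly one letter $s$, and another letter $s'$ comes from a disc $m'\neq m$. The support of each letter other than $s$ meets $\hat D_m$ in at most one point. Since $s$ has two pivots $i,i'$, there must be a third letter $s''$, and we may assume that $i$ is in the support of $s'$ and $i'$ in that of $s''$. In particular $i'\notin\hat D_{m'}$. Now $s'$ has a pivot $j\neq i$. It lies outside $\hat D_m$, hence in the support of $s''$. Thus $s''$ comes from a third disc, and the three blocks meet pairwise in $i$, $i'$ and $j$. This contradicts lemma \ref{blocks}.

So all disc letters of the word come from one disc $m$. If a letter $\xi_i^{\pm1}$ occurs, then $i$ is in the support of one of these disc letters; otherwise $i$ would have to occur in two letters, and the remaining disc letter would make the word loose. Hence $\xi_i$ is $\xi_m$ or one of the $u_r,v_r$ of that disc. Since the word is not loose, every position $r\in\Z/L$ which occurs in it occurs in at least two letters. Any two such positions therefore occur in a common letter and are adjacent in the triangulation. So all of them lie in one triangle $W$. Lemma \ref{local} and, if $m\neq0$, the admissibility of $\xi_m$ prove the claim.

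\emph{Step 4: the simplices of $R(S')$.} By step 3, the edges outside $R(S)$ form one free orbit for each new letter, up to inversion. The triangles outside $R(S)$ form one free orbit for each relation (A)--(D).

There are no other new simplices. A letter $y_r$ or $z_{rr'}$ occurs in exactly two relations. So if a tetrahedron has an edge with such a label, both triangles at that edge are among its faces. By crossing such edges repeatedly we would find faces for all $3L-2\geq7$ relations (B)--(D) of the disc, which is absurd. An edge $t_r$ lies in only one triangle without such edges, so it lies in no tetrahedron either. Finally, every triangle at an edge $\xi_m$ has an edge $t_r$.

\emph{Step 5: the homotopy type.} Let $X_1$ be the union of $R(S)$ and the edges $\xi_m$, $m\in I$. For all discs, add the edges $t_r$ with the triangles (A), then the edges $y_r$ with (B), then the edges $z_{r-1,r}$ with (C). These are elementary expansions along free orbits, so the resulting complex $X_2$ deformation retracts equivariantly onto $X_1$.

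For each disc, the diagonals and the triangles (D) form a free orbit of subdivided $2$-cells, attached to $X_2$ along the translates of the path $(p_rt_r)$. The collar is a homotopy in $X_2$ from this path to $\gamma_m$. Hence
\[ R(S')\simeq_G X_1[\gamma_m : m\in I\cup\{0\}] \]
relative to $X_1$. For $m\in I$, the cycle $\gamma_m$ runs once over an edge $\xi_m$ and otherwise stays in $R(S)$. Its $2$-cells collapse together with those edges, and $R(S)[\gamma]$ remains.
\end{proof}

\subsection{The Realization Theorem}

\begin{theorem}\label{realize}
Let $G$ be a finitely generated group which is not virtually nilpotent. Let $X$ be a $G$-complex in which no nontrivial almost central element has a fixed point. Then $R(S)\simeq_G X$ for some generating set $S$.
\end{theorem}

\begin{proof}
Take $Y$ from proposition \ref{blowup}. By theorem \ref{avoid}, finitely many exceptional sets never cover $G$. So lemma \ref{merge} lets us merge all the orbits, one after another, and $Y$ folds onto $\Cay(G,S_0)$ for a tame generating set $S_0$. Proposition \ref{repair} gives embedded cycles with $X\simeq_G R(S_0)[\gamma_1,\dots,\gamma_k]$. Proposition \ref{cell} gives tame sets $S_0\subseteq S_1\subseteq\dots\subseteq S_k$ with $R(S_j)\simeq_G R(S_{j-1})[\gamma_j]$ relative to $R(S_{j-1})$. All the cycles lie in $R(S_0)$, so $R(S_k)\simeq_G R(S_0)[\gamma_1,\dots,\gamma_k]$.
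\end{proof}

\section{Finiteness Properties}

\subsection{Virtually Nilpotent Groups}

The next lemma adapts Zaremsky's link criterion \cite{Z1} to distances known only up to a bounded error.

\begin{lemma}\label{euclid}
Let $A$ be a lattice in a Euclidean space, with every point of the space within $\delta>0$ of $A$, and let $\lambda\geq100\delta$. Let $f$ map the vertices of a graph $Y$ onto $A$, and call $|f(x)-f(y)|$ the length of a pair $\{x,y\}$. If all pairs of length at most $\lambda-\delta$ are edges and all edges have length at most $\lambda+\delta$, then $\Cl(Y)$ is contractible.
\end{lemma}

\begin{proof}
Well-order the missing edges by nondecreasing length and add them one at a time. When $\{x,y\}$ is added, its length $r$ exceeds $99\delta$. All shorter pairs are already edges, and all edges present have length at most $r+2\delta\leq1.03\,r$. By the parallelogram law, the image of a common neighbour of $x$ and $y$ lies within $r\sqrt{1.03^2-1/4}<0.91\,r$ of the midpoint of $f(x)$ and $f(y)$.

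Choose a vertex $z$ whose image is within $\delta$ of that midpoint. It is a common neighbour of $x$ and $y$ and is adjacent to all the other common neighbours. So the link $\Lambda$ of the new edge is a cone. Adding the edge attaches $[x,y]*\Lambda$ along $\{x,y\}*\Lambda$, and both are contractible. By transfinite induction, $\Cl(Y)$ is homotopy equivalent to the clique complex of the complete graph, which is contractible.
\end{proof}

\begin{proposition}\label{nilpotent}
A finitely generated virtually nilpotent group $G$ has a generating set $S$ with $R(S)$ contractible.
\end{proposition}

\begin{proof}
We use induction on the Hirsch length. If $G$ is finite, take $S=G\setminus\{1\}$. Otherwise let $A\cong\Z^d$, $d\geq1$, be the centre of a torsion-free nilpotent normal subgroup of finite index. $G$ acts on $A$ through a finite group, so it preserves a Euclidean norm on $A\otimes\mathbb{R}$. By induction $G/A$ has a generating set $\bar S$ with $R(\bar S)$ contractible.

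Let $T\ni1$ be a finite symmetric subset of $G$ with image $\bar S\cup\{1\}$. Let $\delta$ exceed the covering radius of $A$ and the norms of the elements of $A\cap T^3$. Put $\lambda=100\delta$ and
\[ S=\{at\mid a\in A,\ |a|\leq\lambda,\ t\in T\}\setminus\{1\}. \]
This set is symmetric, and the quotient map induces a simplicial map from $R(S)$ to $R(\bar S)$.

Up to translation, a simplex of $R(\bar S)$ contains $1$, so its vertices have lifts $t_0,\dots,t_j\in T$. Its preimage is spanned by the elements $at_i$, $a\in A$, and we put $f(at_i)=a$. We have
\[ (at_i)^{-1}(a't_{i'})=(a^{-1}a')^{t_i}\;t_i^{-1}t_{i'}. \]
The element $t_i^{-1}t_{i'}$ can be written as $ct$ with $c\in A$ and $t\in T$, and every such expression has $|c|\leq\delta$. So lemma \ref{euclid} applies and the preimage is contractible. By lemma \ref{fibre}(i), $R(S)$ is contractible. In particular it is connected, so $S$ generates $G$.
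\end{proof}

\subsection{Groups of Type $F_n$ and $F_*$}

\begin{theorem}\label{Fn}
Let $n\geq1$. A finitely generated group is of type $F_n$ if and only if it has an $(n-1)$-connected Rips complex.
\end{theorem}

\begin{proof}
Let $G$ be of type $F_n$. If it is virtually nilpotent, use proposition \ref{nilpotent}. Otherwise apply theorem \ref{realize} to an $(n-1)$-connected $G$-complex with free action. Conversely, a group acting cocompactly with finite stabilizers on an $(n-1)$-connected complex is of type $F_n$ \cite{Br}.
\end{proof}

\begin{corollary}
Having an $(n-1)$-connected Rips complex is a quasi-isometry invariant of finitely generated groups.
\end{corollary}

\begin{proof}
Type $F_n$ is such an invariant \cite{Al}.
\end{proof}

For the last theorem we need two classical facts. By Dicman's lemma, a finite conjugation-invariant set of torsion elements generates a finite normal subgroup \cite[14.5.7]{Ro}. And the orbit space of a simplicial action of a finite group on a finite-dimensional contractible complex is contractible. This is the finite case of the Conner conjecture, see \cite{O}.

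\begin{theorem}\label{Fstar}
A finitely generated group is of type $F_*$ if and only if it has a contractible Rips complex.
\end{theorem}

\begin{proof}
A contractible Rips complex is a contractible $G$-complex. Conversely, let $X$ be a contractible $G$-complex. An almost central element with a fixed point is conjugate into one of finitely many finite stabilizers. So there are finitely many such elements, and they generate a finite normal subgroup $N$. After two barycentric subdivisions, $X/N$ is a contractible $(G/N)$-complex.

Suppose that $gN$ is almost central in $G/N$ and fixes a point of $X/N$. Then some element of $gN$ fixes a point of $X$. That element is almost central because $N$ is finite, so $gN=N$. Theorem \ref{realize} or proposition \ref{nilpotent} therefore gives a generating set $\bar S$ of $G/N$ with $R(\bar S)$ contractible. Let $S$ be the preimage of $\bar S\cup\{1\}$ in $G$, with $1$ removed. Under $R(S)\to R(\bar S)$ the preimage of every simplex is a simplex, so $R(S)$ is contractible by lemma \ref{fibre}.
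\end{proof}

\end{document}
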